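# Hessian Averaging without Storing the Hessian: Subpolynomial Dependence on the Condition Number in Subquadratic Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hessian averaging removes the condition number $\kappa$ from the sample complexity of stochastic least squares, at the price of storing a $d\times d$ matrix. Sharan, Sidford and Valiant (2019) conjectured that this price is unavoidable: every method needs either $\Omega(d^2)$ bits of memory or $d\cdot\mathrm{poly}(\kappa)$ samples. We disprove this conjecture. For every $2\le q\le d$ we give a one-pass method that keeps $\tilde O(d^2/q)$ bits and uses $\tilde O(d)\,q^{O(1)}2^{O(\sqrt{\log q\log\kappa})}$ samples, plus the usual statistical term when the labels are noisy. For polynomially bounded $\kappa$, memory $\tilde O(d^{2-\delta})$ and $d^{1+O(\sqrt\delta)}$ samples suffice. The method regenerates blocks of a fixed multilevel Hessian approximation, bit for bit, from fresh samples. For finite sums we obtain a method with $\tilde O(d^2/q)$ bits that makes $O(q^3)$ passes, whatever the conditioning. These results concern memory and samples, not running time.

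## 1 Introduction

This paper studies the finite-sum and expectation forms of least squares,

$$\min_{w\in\mathbb R^d} f(w):=\frac1m\sum_{i=1}^m F(w,\zeta_i),\tag{1.1}$$

$$\min_{w\in\mathbb R^d} f(w):=\mathbb E_\zeta[F(w,\zeta)],\tag{1.2}$$

where $\zeta=(a,b)$ and $F(w,\zeta)=\frac12(a^Tw-b)^2$. Let $\kappa$ bound the condition number of $\nabla^2f$.

For (1.2) with Gaussian data, the average of $O(d)$ sampled Hessians approximates $\nabla^2 f$ within a constant factor. A Newton method built on this average needs $O(d)$ samples per iteration in the noiseless case, and its rate does not depend on $\kappa$. However, it stores $d^2$ numbers. Accelerated stochastic gradient descent stores $O(d)$ numbers and uses $\tilde O(d\sqrt\kappa)$ samples [10].

O'Leary-Roseberry and Bollapragada [20] meet this obstacle directly. Their convergence theory uses the full averaged Hessian, while for large problems they keep only its diagonal. Can the benefit of Hessian averaging be had without the storage? The expected answer has been no.

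**Conjecture (Sharan, Sidford and Valiant [23], paraphrased).** *For every $\kappa\le\mathrm{poly}(d)$ there is a distribution over Gaussian designs of condition number $\kappa$ with the following property. Any algorithm that recovers a unit vector $w^*$ from a stream of examples $(a,a^Tw^*)$, to small constant error with constant probability, needs either $\Omega(d^2)$ bits of memory or $d\cdot\mathrm{poly}(\kappa)$ examples.*

We show that the conjecture is false.

### 1.1 Related Work

**Hessian averaging and low-memory methods.** Hessian averaging is analyzed with exact gradients in [18, 11] and with adaptively sampled gradients in [20]. These analyses assume that a full matrix is stored. To our knowledge, the best previous worst-case bound for (1.2) in subquadratic memory is that of Jain et al. [10]. Kelner et al. [13] do better when the spectrum consists of a few narrow clusters.

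**Memory lower bounds.** For isotropic Gaussian regression, [23] showed that limited memory forces the sample size to grow with the precision. The bound was recently sharpened to $\Omega(d\log(1/\epsilon))$ [21]. Other lower bounds treat one pass over a fixed data set [5] and nonsmooth optimization [16, 17].

**Techniques.** Section 3 uses the block Wiedemann method [26, 4] inside Dixon's lifting [6], a combination due to Eberly et al. [7]. Its reconstruction step is a matrix version of vector rational reconstruction [3], and its use of Nisan's generator [19] follows Indyk [9]. The closest result to that section is the linear-space solver of Liu, Nguyen and Yang [15], which corresponds to $q=d$.

Section 4 adapts an idea of Saks and Zhou [22], who use randomly shifted rounding to make recomputation consistent inside a recursion. Such rounding also underlies reproducible learning [8]. Whitening a covariance in stages appears in [12].

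### 1.2 Contributions

1. For (1.1), we compute the minimizer in $O(q^3)$ cyclic passes with $\tilde O(d^2/q)$ bits (Corollary 3.4). The main step shows that a block of an inverse matrix, bordered by random columns, is a quotient of two matrices with short integer entries (Lemma 3.2).

2. For (1.2), we prove the trade-off in the last row of Table 1 (Theorem 4.2). For every $\beta\in(0,1]$, its first term is at most $\tilde O(d)\,q^{O(1/\beta)}\kappa^\beta$.

3. We disprove the conjecture (Corollary 4.3). For every polynomially bounded $\kappa$, memory $o(d^2)$ and $d^{1+o(1)}$ samples suffice. Even with $\tilde O(d)$ bits, condition number $d^c$ with $c\ge1$ costs only $d^{O(\sqrt c)}$ samples.

| Method | Memory | Samples |
|---|---|---|
| Full Hessian averaging | $\tilde O(d^2)$ | $\tilde O(d)+O(d\sigma^2/\epsilon)$ |
| Accelerated stochastic gradient [10] | $\tilde O(d)$ | $\tilde O(d\sqrt\kappa)+O(d\sigma^2/\epsilon)$ |
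| Theorem 4.2 | $\tilde O(d^2/q)$ | $\tilde O(d)\,q^{O(1)}2^{O(\sqrt{\log q\log\kappa})}+O(d\sigma^2/\epsilon)$ |

*Table 1: Cost of reaching excess risk $\epsilon$ in (1.2) with Gaussian data and noise variance $\sigma^2$.*

### 1.3 Organization

Section 2 reduces (1.2) to applying a preconditioner. Section 3 develops an exact solver and treats (1.1). Section 4 uses that solver to build the preconditioner from a stream. Section 5 concludes.

### 1.4 Notation

We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|x\|_H^2=x^THx$. Logarithms are binary. The notation $\tilde O$ hides factors polynomial in $\log(d\kappa/\epsilon)$, or in the word length for (1.1).

Throughout, $q$ is an integer with $2\le q\le d$, and $r=\lceil d/q\rceil$, so that $d\le qr\le2d$. The coordinates are split into at most $q$ consecutive *groups* of size at most $r$. For a group $J$, the matrix $E_J$ consists of the corresponding columns of the identity.

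## 2 Hessian Averaging with Bounded Memory

We use the model of [23]. An algorithm reads samples one at a time. Its *memory* is the number of bits it retains from one sample to the next, and computation between samples is unrestricted. We count all reused random bits as memory.

**Assumption 2.1 (Data).** The samples in (1.2) are independent and identically distributed, and:

1. $b=a^Tw^*+\xi$, where $\|w^*\|\le1$, $\mathbb E[\xi\mid a]=0$ and $\mathbb E[\xi^2\mid a]\le\sigma^2\le1$.
2. $H=\mathbb E[aa^T]$ satisfies $\kappa^{-1}I\preceq H\preceq I$, where $\kappa\ge2$.
3. $\mathbb E\exp((x^Ta)^2/\psi^2)\le2$ whenever $\|x\|_H\le1$.

The bounds $\kappa,\sigma,\psi$ are known, and constants may depend on $\psi$. Every centered Gaussian design satisfies the last condition with $\psi=2$. Note that $f(w)-f(w^*)=\frac12\|w-w^*\|_H^2$. For a target $\epsilon\in(0,\frac12]$, put

$$\ell=\lceil\log(d\kappa/\epsilon)\rceil.$$

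For a set $S$ of fresh samples, let $\nabla^2F_S=|S|^{-1}\sum_{i\in S}a_ia_i^T$. Bernstein's inequality and a net argument [25, Sections 2.8 and 4.6] give the following standard bounds.

**Lemma 2.1.** *There is $c_1>0$ such that, for all $\eta\in(0,1)$ and fixed $x,y$ with $\|x\|_H,\|y\|_H\le1$,*

$$\mathbb P\big(|x^T(\nabla^2F_S-H)y|>\eta\big)\le2e^{-c_1\eta^2|S|},$$

$$\mathbb P\big(\|H^{-1/2}\nabla^2F_SH^{-1/2}-I\|>\eta\big)\le2\cdot9^de^{-c_1\eta^2|S|}.$$

**Adaptive gradient sampling.** As in [20], the outer iteration takes Newton-type steps with growing gradient samples:

$$w_0=0,\qquad w_{k+1}=w_k-\widetilde H^{-1}\nabla F_{X_k}(w_k).\tag{2.1}$$

Here $\nabla F_{X_k}$ is the mean gradient over a fresh sample set $X_k$.

**Lemma 2.2.** *Suppose $\widetilde H$ is fixed and $\frac34H^{-1}\preceq\widetilde H^{-1}\preceq H^{-1}$. With probability at least $9/10$, iteration (2.1) reaches $\|w_K-w^*\|_H^2\le\epsilon$ in $K=\lceil\log(20/\epsilon)\rceil$ steps. Apart from the products with $\widetilde H^{-1}$, it uses $O(d\ell)$ bits and $O(d\ell+d\sigma^2/\epsilon)$ samples.*

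*Proof.* Let $e_k=H^{1/2}(w_k-w^*)$ and $x=H^{-1/2}a$. Let $c_2$ bound $\mathbb E(v^Tx)^4$ over unit vectors $v$. A single gradient, multiplied by $H^{-1/2}$, equals $xx^Te_k-\xi x$. It has mean $e_k$ and second moment at most $c_2d\|e_k\|^2+d\sigma^2$.

Take $|X_k|=\lceil16d(c_2+2^k\sigma^2)\rceil$. Round the running sums and iterates to $O(\ell)$ binary places, so that rounding changes $e_{k+1}$ by at most $\tau=2^{-K/2}/4$. Then

$$\mathbb E\|e_{k+1}\|^2\le2\Big(\frac1{16}+\frac{c_2d}{|X_k|}\Big)\mathbb E\|e_k\|^2+\frac{2d\sigma^2}{|X_k|}+2\tau^2\le\frac14\mathbb E\|e_k\|^2+\frac{2^{-k}}4 .$$

Since $\|e_0\|\le1$, induction gives $\mathbb E\|e_k\|^2\le2^{-k}$. Hence $\mathbb P(\|e_K\|^2>\epsilon)\le1/20$.

There are $2^{O(\ell)}$ iterates and running sums, each with second moment $2^{O(\ell)}$. By Markov's inequality, all have magnitude $2^{O(\ell)}$ except with probability $1/20$. ∎

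**Hessian averaging in levels.** We will take $\widetilde H^{-1}=P_hP_h^T$, where

$$P_0=I,\qquad P_{t+1}=P_tR_t,\qquad G_t=P_t^THP_t.$$

The factor $R_t$ whitens an additive approximation $M_t$ of $G_t$.

**Lemma 2.3.** *Let $0<\rho\le\kappa^{-1/h}/300$. Suppose that, for each $t<h$,*

$$G_t\preceq M_t\preceq G_t+2\rho I,\qquad(1-\rho)I\preceq R_t^TM_tR_t\preceq I.\tag{2.2}$$

*Then $\frac34H^{-1}\preceq P_hP_h^T\preceq H^{-1}$. Moreover, $G_0\preceq I$, and (2.2) at level $t$ implies $G_{t+1}\preceq I$.*

*Proof.* We have $G_{t+1}=R_t^TG_tR_t\preceq R_t^TM_tR_t\preceq I$. Put $x_t=1/\lambda_{\min}(G_t)$. Since $M_t\preceq(1+2\rho x_t)G_t$, we get $x_{t+1}\le(1+2\rho x_t)/(1-\rho)$. Starting from $x_0\le\kappa$, this gives

$$x_h\le\frac1{1-3\rho}+(3\rho)^h\kappa\le\frac43.$$

Finally, $H^{1/2}P_hP_h^TH^{1/2}$ has the same eigenvalues as $G_h$. ∎

Neither $M_t$ nor $R_t$ fits in memory. Section 3 lets us compute a block of $R_t$ from products with $M_t$. The number of products must not depend on $\rho$, because this number is raised to the power $h$ in the recursion.

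## 3 Deterministic Sampling Analysis

**Assumption 3.1 (Exact access).** $L\ge\log d+10$ is an integer, and $M\in\mathbb Z^{d\times d}$ is symmetric with $I\preceq M\preceq2^LI$. We access $M$ through *products* $Y\mapsto MY$, where $Y$ is a stored integer matrix with at most $3r$ columns and $O(L)$-bit entries.

For (1.1) with integer data and $M=\sum_ia_ia_i^T$, one product costs one cyclic pass.

### 3.1 Modular Solves

**Lemma 3.1.** *One can randomly choose a prime $p\in(2^{8L},2^{8L+1}]$ and $O(drL)$ further bits so that the following holds with probability at least $1-2^{-2L}$. The matrix $M$ is invertible modulo $p$. For every $Y$ with at most $3r$ columns, $M^{-1}Y\bmod p$ can be computed with $O(q)$ products and $O(drL)$ bits.*

*Proof.* Choose $p$ uniformly among the primes in the interval, of which there are at least $2^{7L}$. The product of the leading principal minors of $M$ is a positive integer of size at most $2^{d^2L}$. Thus $p$ divides it with probability at most $d^22^{-7L}$. Assume that it does not.

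Over $\mathbb F_p$, draw a uniform diagonal matrix $\Gamma$ and uniform $d\times r$ matrices $U,U'$. Set $A=M\Gamma$ and

$$\mathcal K=[U,AU,\dots,A^{q-1}U],\qquad\mathcal K'=[U',A^TU',\dots,(A^T)^{q-1}U'].$$

We claim that, with high probability, $\Gamma$ is invertible and both $\mathcal K$ and $\mathcal K'$ have rank $d$.

First, over the algebraic closure, some diagonal $\Gamma$ gives $M\Gamma$ distinct nonzero eigenvalues. This is Wiedemann's observation [26], and it follows by induction on the dimension. Choose the first $d-1$ diagonal entries for the leading submatrix and set the last to zero. The eigenvalues are then distinct, so the discriminant is a nonzero polynomial in $\Gamma$. Its product with $\det(M\Gamma)$ is therefore also a nonzero polynomial.

For such a $\Gamma$, the matrix $A$ has a cyclic vector $v$. The choice $U=[v,A^qv,\dots,A^{(r-1)q}v]$ gives $\mathcal K$ rank $d$, and the same argument applies to $\mathcal K'$. Hence the product of $\det\Gamma$ and suitable $d\times d$ minors of $\mathcal K$ and $\mathcal K'$ is a nonzero polynomial of degree at most $3d^2$. By the Schwartz–Zippel lemma, the claim fails with probability at most $3d^2/p$.

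When the claim holds, the system

$$(\mathcal K'^TA\mathcal K)\,Z=\mathcal K'^TY$$

is solvable, and every solution satisfies $M^{-1}Y=\Gamma\mathcal KZ$. The system is specified by the blocks $U'^TA^iU$ for $1\le i<2q$ and $U'^TA^iY$ for $0\le i<q$. Computing them takes $O(q)$ products. These blocks and $Z$ contain $O(qr^2)=O(dr)$ field elements. Horner's rule evaluates $\mathcal KZ$ with $O(q)$ more products. The matrices $\mathcal K,\mathcal K'$ are never stored. ∎

### 3.2 Short Matrix Fractions

An entry of $M^{-1}$ may have a denominator of $dL$ bits. Recovering it alone from residues would take about $d$ modular solves. Recovering a whole block at once will take only $O(q)$.

Set $T=2^{3qL}$. Call a pair $(D,N)$ of square integer matrices *short* if $D$ is nonsingular and all entries of both have magnitude at most $T^{14}$. We use two published results.

- **Transference [1].** If all nonzero vectors of a full-rank lattice in $\mathbb R^n$ have length at least $\tau$, then its dual contains $n$ linearly independent vectors of length at most $n/\tau$.
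- **Nisan's generator [19].** For $s\ge\log d$, there is an explicit map from $O(s\log d)$ random bits to $d$ blocks of $s$ bits with the following property. For any program that reads the blocks once, in order, and has at most $2^s$ states between blocks, the acceptance probability is within $2^{-s}$ of its value on uniform blocks.

**Lemma 3.2.** *There is a random matrix $\Omega\in\{0,\dots,T^4-1\}^{d\times r}$, specified by a seed of $O(drL\log d)$ bits, for which the following holds with probability at least $1-2^{1-2L}$. Let $V$ be any integer matrix with $d$ rows, at most $2r$ columns and entries of magnitude at most $2^L$. Put $B=[V,\Omega]$. Then $B^TM^{-1}B=ND^{-1}$ for some short pair $(D,N)$.*

*Proof.* Put $\tau=T^{-4}$. Call $v\in\mathbb Z^d$ *small* if $\|v\|_1\le T^2$. Call $\theta\in M^{-1}\mathbb Z^d$ *tame* if $v^T\theta$ has denominator at most $T$ for every $v\in\mathbb Z^d$.

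*Step 1.* We show that if $\theta$ is not tame, then some small $v$ satisfies

$$\operatorname{dist}(t\,v^T\theta,\mathbb Z)\ge2\tau\qquad\text{for }t=1,\dots,T.\tag{3.1}$$

Suppose no such $v$ exists. Then for each small $v$ there is a rational $\phi(v)$, with denominator at most $T$, such that $|v^T\theta-\phi(v)|<2\tau$. It is unique, since distinct rationals of this kind differ by at least $T^{-2}$.

If $v$, $v'$ and $v+v'$ are small, then $\phi(v)+\phi(v')-\phi(v+v')$ has denominator at most $T^3$ and magnitude below $6\tau<T^{-3}$. It therefore vanishes. Building $v$ from signed coordinate vectors, we obtain a vector $\theta'$ with $\phi(v)=v^T\theta'$ for all small $v$.

Each row $v$ of $M$ is small and has $v^T\theta\in\mathbb Z$, so $\phi(v)=v^T\theta$ by uniqueness. Thus $M\theta'=M\theta$, and $\theta'=\theta$. It follows that $v^T\theta$ has denominator at most $T$ for all small $v$. In particular, so does each coordinate $\theta_j$.

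For arbitrary $v\in\mathbb Z^d$, reduce each $v_j$ modulo the denominator of $\theta_j$. This produces a small vector and changes $v^T\theta$ by an integer. So $\theta$ is tame, a contradiction.

*Step 2.* Fix a non-tame $\theta$, and call a column $\omega$ *bad* if $\operatorname{dist}(\omega^T\theta,\mathbb Z)<\tau$. Let $\omega$ be uniform on $\{0,\dots,T^4-1\}^d$, and take $v$ from (3.1).

At most one of $\omega,\omega+v,\dots,\omega+Tv$ is bad. The law of each is within total variation distance $T\|v\|_1/T^4\le1/T$ of the law of $\omega$. Hence $\omega$ is bad with probability at most $2/T$. For uniform $\Omega$, all $r$ columns are bad with probability at most $(2/T)^r\le2^{-2dL}$.

A program can decide this event by reading the rows of $\Omega$ and accumulating $\Omega^T\theta$ modulo $\mathbb Z^r$. It has at most $(\det M)^r\le2^{drL}$ states, and each row has at most $24dL$ bits. We generate $\Omega$ by Nisan's generator with $s=24drL$. The probability of the event is then at most $2^{1-2dL}$.

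Tameness and badness depend only on $\theta$ modulo $\mathbb Z^d$, and there are $\det M\le2^{dL}$ such classes. So, except with probability $2^{1-dL}\le2^{1-2L}$, every non-tame $\theta$ has a column of $\Omega$ that is not bad. Assume this from now on.

*Step 3.* Let $B$ have $n\le3r$ columns, and consider the lattice $\mathbb Z^n+B^TM^{-1}\mathbb Z^d$. Take a nonzero vector $z+B^T\theta$ in it. If $\theta$ is tame, every nonzero coordinate has magnitude at least $1/T$. Otherwise, Step 2 gives a coordinate of magnitude at least $\tau$. In both cases the vector has length at least $\tau$.

The dual lattice is $\{y\in\mathbb Z^n:M^{-1}By\in\mathbb Z^d\}$. By transference it contains $n$ independent vectors of length at most $nT^4\le T^5$. Use them as the columns of $D$. Then $N=B^TM^{-1}BD$ is integral. Since $\|B^TM^{-1}B\|\le dnT^8\le T^9$, the pair $(D,N)$ is short. ∎

### 3.3 Exact Solves

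**Theorem 3.3 (Exact blocks of the inverse).** *Suppose Assumption 3.1 holds, and let $V$ be as in Lemma 3.2. With probability at least $1-2^{-L}$, one can determine $V^TM^{-1}V$ exactly using $O(q^2)$ products and $O(drL\log d)$ bits. The implied constants are absolute.*

*Proof.* Assume the events of Lemmas 3.1 and 3.2. Put $B=[V,\Omega]$, $X=B^TM^{-1}B$ and $Q=p^{11q}>T^{29}$. The denominators in $X$ are coprime to $p$, so $X\bmod Q$ is defined.

We first compute this residue by Dixon's lifting. Write $B\equiv\sum_{i<11q}p^iB_i\pmod Q$, with digits in $[0,p)$. Each $B_i$ is computable from $V$ and the seed. Starting from $Z_0=0$, set

$$Y_i=M^{-1}(Z_i+B_i)\bmod p,\qquad Z_{i+1}=(Z_i+B_i-MY_i)/p,$$

where $Y_i$ has entries in $[0,p)$. The matrices $Z_i$ are integral, with entries of magnitude at most $2+d2^L$. Telescoping gives $M\sum_ip^iY_i\equiv B\pmod Q$. Hence

$$X\equiv\sum_{i<11q}p^iB^TY_i\pmod Q.$$

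We accumulate this sum in $O(r^2qL)=O(drL)$ bits and discard each $Y_i$ after use. The $11q$ steps take $O(q^2)$ products.

Next, search for any short pair $(D',N')$ with $XD'\equiv N'\pmod Q$. This uses no products. The pair $(D,N)$ of Lemma 3.2 shows that one exists. Since $X$ is symmetric,

$$N^TD'=D^TXD'\equiv D^TN'\pmod Q.$$

The entries of $N^TD'-D^TN'$ have magnitude at most $6rT^{28}<Q$, so they vanish. As $D$ is nonsingular, $XD'=N'$. Thus the stored pair represents $X=N'D'^{-1}$ exactly, and $V^TM^{-1}V$ is a submatrix of $X$. ∎

**Corollary 3.4 (Finite sums).** *Suppose the data in (1.1) are integers, $M=\sum_ia_ia_i^T$ satisfies Assumption 3.1, and $\sum_ib_i^2\le2^L$. With probability at least $1-2^{-L}$, the minimizer can be computed to $L$ binary places in $O(q^3)$ cyclic passes with $O(d^2L\log(d)/q)$ bits.*

*Proof.* One pass gives $g=\sum_ib_ia_i$, whose entries have magnitude at most $2^L$. For each group $J$, apply Theorem 3.3 with $V=[E_J,g]$ and round $E_J^TM^{-1}g$. The success event does not depend on $V$, so the same random choices serve all groups. ∎

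## 4 Stochastic Sampling Analysis

Theorem 3.3 needs exact products with one fixed matrix, whereas a stream gives a different Hessian average each time. We now remove this discrepancy. Set

$$h=\Big\lceil\sqrt{\log\kappa/\log q}\Big\rceil,\qquad L=C_0\ell,$$

where $C_0$ is a large integer constant. Note that $h\log q\le2\ell$. Let $\rho$, $\Delta$ and $\Delta'$ be, in turn, the largest powers of two satisfying

$$\rho\le\frac{\kappa^{-1/h}}{300},\qquad\Delta\le\frac{\rho}{16\sqrt{d\ell}},\qquad\Delta'\le\frac{\rho}{8d}.$$

### 4.1 Reproducible Hessian Averages

Fix a level $t$. Suppose that $G_t\preceq I$ and that we can multiply by $P_t$ exactly. An *estimate* of the block $(J',J)$ of $G_t$ is

$$(P_tE_{J'})^T\,\nabla^2F_S\,(P_tE_J),\qquad|S|=\lceil C_1q^2d\ell^2/\rho^2\rceil.\tag{4.1}$$

We first compute the two thin matrices. We then accumulate (4.1) over fresh samples, with $O(\ell)$ bits per entry.

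Call the estimate *accurate* if its error is at most $\Delta/q$ in each entry and at most $\rho/(4q)$ in spectral norm. Apply the two parts of Lemma 2.1 with $\eta=\Delta/(2q)$ and $\eta=\rho/(8q)$, leaving half of each tolerance for rounding. If $C_1$ is large in terms of $C_0$, then, except with probability $2^{-L}$, the estimate is accurate and its running sums stay bounded by a constant.

**Setup of level $t$.** Fix a prime $\pi\in(d,2d]$.

1. Draw and store independent uniform $\alpha_i,\beta_i\in\{0,\dots,\pi-1\}$ for $i\le d$. They define the shifts $u_{ij}=((\alpha_i+\beta_ij)\bmod\pi)/\pi$.
2. Estimate each block of $G_t$ once. These estimates form a matrix $\widehat G_t$, which is not stored. Define
$$(A_t)_{ij}=\big\lfloor(\widehat G_t)_{ij}/\Delta+u_{ij}\big\rfloor,\qquad M_t=\tfrac\Delta2(A_t+A_t^T)+\rho I.$$
3. Call $(i,j)$ *exceptional* if $(\widehat G_t)_{ij}/\Delta+u_{ij}$ is at distance at most $2/q$ from an integer. Before discarding a block, store its exceptional positions and their values $(A_t)_{ij}$.

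**Lemma 4.1.** *Condition on the setup estimates, and suppose they are accurate.*

1. *Any later accurate estimate of a block, together with the stored data, determines that block of $A_t$ exactly.*
2. *The expected number of exceptional positions is at most $5d^2/q$.*
3. *Except with probability $32de^{-16\ell}$, we have $G_t+\frac\rho2I\preceq M_t\preceq G_t+2\rho I$.*

*Proof.* Two accurate estimates of an entry differ by at most $2\Delta/q$. At a non-exceptional position they give the same floor, and at an exceptional position the value is stored. This proves the first claim.

The shifts are independent of $\widehat G_t$, and each is uniform on $\pi$ equally spaced points. So a position is exceptional with probability at most $4/q+1/\pi\le5/q$. This proves the second claim.

For the third, let $z_i^T$ be row $i$ of $A_t-\widehat G_t/\Delta$. The rows are independent. Within a row, the entries are pairwise independent and have magnitude at most one. Their means have magnitude at most $1/\pi$, because $\mathbb E\lfloor x+u_{ij}\rfloor=\lfloor\pi x\rfloor/\pi$. Therefore $\|z_i\|^2\le d$ and $\mathbb E[z_iz_i^T]\preceq2I$.

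The matrix Chernoff bound [24] states that independent $d\times d$ matrices $0\preceq Y_i\preceq I$ with $\|\sum_i\mathbb EY_i\|\le\mu$ satisfy

$$\mathbb P\Big(\Big\|\sum_iY_i\Big\|\ge x\Big)\le d\,e^{(e-1)\mu-x}.$$

Apply it with $Y_i=z_iz_i^T/d$, $\mu=2$ and $x=16\ell$. Except with the stated probability,

$$\|\Delta A_t-\widehat G_t\|\le4\Delta\sqrt{d\ell}\le\rho/4.$$

There are at most $q$ groups, so accuracy also gives $\|\widehat G_t-G_t\|\le\rho/4$. Symmetrizing yields $\|M_t-\rho I-G_t\|\le\rho/2$. ∎

### 4.2 The Recursive Preconditioner

We define $R_t$ as a deterministic function of $M_t$. Every successful recomputation then returns the same matrix.

For a group $J$, let $M_{t,J}$ be $M_t$ with all rows and columns after group $J$ replaced by those of the identity. Take the Cholesky factorization $E_J^TM_{t,J}^{-1}E_J=U_J^TU_J$, and define $W_t$ by

$$W_tE_J=M_{t,J}^{-1}E_JU_J^{-1}.$$

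These columns are $M_t$-orthonormal and are supported on the groups up to $J$. They are also $M_t$-orthogonal to every vector supported on earlier groups. Hence $W_t^TM_tW_t=I$.

Let $R_t$ be $(1-\rho/4)W_t$ with each entry rounded down to a multiple of $\Delta'$. The rounding error has norm at most $d\Delta'\le\rho/8$, and $\|M_t^{1/2}\|\le2$. So the singular values of $M_t^{1/2}R_t$ lie in $[1-\rho/2,1]$. Together with Lemma 4.1, this gives (2.2). Since $M_t\succeq\frac\rho2I$, the entries of $R_t$ have $O(\ell)$ bits.

The matrices are accessed through three mutually recursive routines.

- **Product with $P_t$ or $P_t^T$.** Apply the factors $R_0,\dots,R_{t-1}$, or their transposes, in the appropriate order and in exact arithmetic. Request their blocks one at a time.
- **Block $(J',J)$ of $R_t$.** Apply Theorem 3.3, with fresh random bits, to $M=(2/\Delta)M_{t,J}$ and $V=[E_{J'},E_J]$. The result determines the block. This $M$ is integral and satisfies $I\preceq M\preceq(4/\Delta)I\preceq2^LI$.
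- **Product with $(2/\Delta)M_{t,J}$.** Regenerate the required blocks of $A_t$ one at a time by Lemma 4.1, and accumulate their contributions. Each block takes two products with $P_t$ and one estimate.

A product with $P_t$ calls products with $P_{t'}$ only for $t'<t$, so the recursion terminates.

The complete method sets up levels $0,\dots,h-1$ in order. It then runs (2.1) with $\widetilde H^{-1}=P_hP_h^T$. It aborts if a search fails or a storage limit is exceeded.

### 4.3 Complexity Analysis

**Theorem 4.2 (Memory–sample trade-off).** *Suppose Assumption 2.1 holds, and let $2\le q\le d$. With probability at least $4/5$, the method returns $w$ with $\|w-w^*\|_H^2\le\epsilon$. It reads each sample once, keeps $O(d^2\ell^3/q)$ bits, and uses at most*

$$d\,\ell^3\,q^{O(1)}\,2^{O(\sqrt{\log q\,\log\kappa})}+O(d\sigma^2/\epsilon)$$

*samples.*

*Proof.* *Samples.* Let $n_t$ bound the number of estimates made during one product with $P_t$ or $P_t^T$, with $n_0=0$. The factor $R_t$ has at most $q^2$ blocks. Each takes $O(q^2)$ products in Theorem 3.3, and each such product regenerates at most $q^2$ blocks of $A_t$. Thus

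$$n_{t+1}\le n_t+O(q^6)(2n_t+1),\qquad\text{so}\qquad n_h\le q^{O(h)}.$$

The setup of level $t$ takes at most $q^2(2n_t+1)$ estimates, and (2.1) takes $O(\ell)$ products. In total there are $\ell\,q^{O(h)}$ estimates, and no more calls to Theorem 3.3 than that. This count does not depend on $C_0$ or $C_1$.

By (4.1), each estimate uses $O(q^2d\ell^2\kappa^{2/h})$ samples. The two thin matrices are held fixed while these samples are read, so the factor $\kappa^{2/h}$ is not compounded by the recursion. The number of Hessian samples is therefore

$$d\,\ell^3q^{O(h)}\kappa^{2/h}=d\,\ell^3q^{O(1)}2^{O(\sqrt{\log q\log\kappa})}.$$

Lemma 2.2 accounts for the gradient samples.

*Correctness.* Until the first failure, every level that has been set up satisfies (2.2) and every product is exact. By Lemma 2.3, the hypothesis $G_t\preceq I$ of Section 4.1 then holds at the next level. The possible failures are as follows.

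- An estimate is inaccurate, or a call to Theorem 3.3 fails. Each has conditional probability at most $2^{-L}$, and there are $\ell q^{O(h)}=2^{O(\ell)}$ of them. For large $C_0$ their total probability is at most $1/40$.
- Part 3 of Lemma 4.1 fails at some level. This has probability at most $32hde^{-16\ell}\le1/40$.
- There are more than $100hd^2/q$ exceptional positions in all. By Markov's inequality, this has probability at most $1/20$.

If none of these occurs, the method agrees with (2.1) for a fixed $\widetilde H$. By Lemma 2.3, this matrix satisfies the hypothesis of Lemma 2.2. It is determined during the setup, so it is independent of the gradient samples. The overall failure probability is at most $1/10+1/10$.

*Memory.* The shifts and exceptional entries take $O(hdr\ell)$ bits. A product with $P_t$ holds $O(dr)$ numbers of $O(h\ell)$ bits each, as does the routine that forms an estimate. A call to Theorem 3.3 holds $O(dr\ell\log d)$ bits. Since $h\le2\ell$, every active routine holds $O(dr\ell^2)$ bits. At most $O(h)$ routines are active at once. The total is $O(dr\ell^3)=O(d^2\ell^3/q)$. ∎

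**Corollary 4.3 (The conjecture is false).** *Fix $c\ge1$, and suppose Assumption 2.1 holds with $\sigma=0$ and $\kappa\le d^c$. With probability at least $4/5$, one can recover $w^*$ to Euclidean error $1/d$ within either of the following budgets:*

1. *$\tilde O(d^{2-\delta})$ bits and $d^{1+O(\sqrt{c\delta})}$ samples, for any fixed $\delta\in(0,1]$ and all large $d$;*
2. *$d^2/2^{\Omega(\sqrt{\log d})}$ bits and $d\cdot2^{O((\log d)^{3/4})}$ samples, with constants depending on $c$.*

*In particular, whenever $\kappa=d^{\Theta(1)}$, memory $o(d^2)$ and $d\,\kappa^{o(1)}$ samples suffice.*

*Proof.* Use $d^c$ as the bound on $\kappa$ and take $\epsilon=d^{-c-2}$. Then $\|w-w^*\|^2\le d^c\epsilon=d^{-2}$ and $\ell=O(c\log d)$. Apply Theorem 4.2 with $q=\lceil d^\delta\rceil$ and with $q=\lceil2^{\sqrt{\log d}}\rceil$. ∎

**Remark 4.1.** We comment on the scope of these results.

- **Normalization.** The guarantee holds for each design, and hence for every distribution over designs. If the scale of a Gaussian design is unknown, the norm of one sample determines $\|H\|$ within a factor $\mathrm{poly}(d)$ with high probability. Rescaling by a power of two then changes only $c$.
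- **Scratch space.** Between samples, the method can be implemented with exhaustive searches over objects no larger than those it stores, integer arithmetic, and determinants. Determinants need only polylogarithmic space [2]. So the memory bound does not hide a large temporary workspace.
- **Running time.** Exhaustive search for a short pair takes exponential time. When $q\ge\sqrt d$, the lattice $\{(y,z):Xy\equiv z\bmod Q\}$ has dimension $O(q)$. The LL and Lovász reduction algorithm [14] then loses only a factor $2^{O(q)}$, which is absorbed by replacing $Q$ with a constant power of itself. In that range, polynomial time per sample suffices.

## 5 Conclusions

An averaged Hessian need not be stored to serve as a preconditioner. Fresh samples and a short list of exceptions reproduce its rounded blocks exactly, and the resulting matrix can be inverted with a number of products that depends only on the memory saving. This gives a dependence on $\kappa$ below every fixed power and refutes the conjecture of [23], even for polynomially subquadratic memory.

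The method is not practical as it stands. Its bound improves on accelerated stochastic gradient descent only when $\kappa$ exceeds a large fixed power of $q\ell$, and we have no polynomial-time implementation for small $q$. We also prove no lower bound, and the results do not exclude an unavoidable overhead polynomial in $q$.
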